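# Small Carleson perturbations of complex elliptic systems: all exponents, and a counterexample

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L_0$ be a divergence form elliptic system in $\mathbb R^{n+1}_+$ with complex, bounded, measurable, $t$-independent coefficients. We prove that solvability of each of the Dirichlet, Regularity and Neumann problems survives small Carleson perturbations, and so does boundedness of the layer potentials. The exponent is arbitrary. Neither De Giorgi–Nash estimates nor invertibility of layer potentials is assumed. We also show that $t$-independence cannot be dropped: the Fefferman–Kenig–Pipher perturbation theorem is false for a single equation with complex coefficients.

## 1. Introduction and Statements of Results

We study operators $L=-\operatorname{div}A\nabla$ acting on $\mathbb C^m$-valued functions in $\mathbb R^{n+1}_+=\{(x,t):x\in\mathbb R^n,\ t>0\}$, $n\ge2$. The matrix $A$ is complex and measurable, and
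$$\operatorname{Re}\langle A\xi,\xi\rangle\ge\lambda|\xi|^2,\qquad |A\xi|\le\Lambda|\xi|,\qquad \xi\in\mathbb C^{(n+1)m}.\tag{1.1}$$
Let $\Delta(x,t)$ be the ball of radius $t$ about $x$ in $\mathbb R^n$, and let $W(x,t)=\Delta(x,t)\times(t/2,3t/2)$. The discrepancy $E=A_1-A_0$ between two such matrices is measured by
$$\|E\|_{\mathcal C}=\sup_Q\Big(\frac1{|Q|}\int_0^{\ell(Q)}\!\!\int_Q\sup_{W(x,t)}|E|^2\,\frac{dx\,dt}{t}\Big)^{1/2}.$$

Hofmann, Mayboroda and Mourgoglou [HMM, Theorems 1.12 and 1.35] proved that solvability passes from $L_0$ to $L_1$ when $\|E\|_{\mathcal C}$ is small, under the following hypotheses:

- $m=1$, and $L_0$, $L_0^*$ satisfy De Giorgi–Nash estimates with some exponent $\alpha_0$;
- the boundary layer potentials of $L_0$ are invertible;
- $n/(n+\alpha_0)<p<2+\varepsilon$, with dual exponents for the Dirichlet problem;
- $A_0$ is independent of $t$.

They left the case of a $t$-dependent complex $A_0$ as an open problem. We remove the first three hypotheses and show that the fourth cannot be removed.

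Write $\operatorname{av}_r(F;S)=(|S|^{-1}\int_S|F|^r)^{1/r}$ and $F_W(y,t)=\operatorname{av}_2(F;W(y,t))$. Set
$$\widetilde NF(x)=\sup_{|y-x|<t}F_W(y,t),\qquad \mathcal AF(x)=\Big(\iint_{|y-x|<t}|F|^2\frac{dy\,dt}{t^{n+1}}\Big)^{1/2},\qquad \|F\|_{T^p}=\|\mathcal AF\|_p.$$
Let $X^p$ be the space of $u\in W^{1,2}_{loc}$, modulo constants, with $\|u\|_{X^p}=\|\widetilde N\nabla u\|_p<\infty$. The Hardy space $H^p(\mathbb R^n)$ means $L^p$ when $p>1$.

We treat several boundary conditions at once. Fix an orthogonal projection $\pi$ on $\mathbb C^m$, and put
$$\mathcal Y=\{u\in L^{2(n+1)/(n-1)}:\nabla u\in L^2\},\qquad V=\{u\in\mathcal Y:\pi u(\cdot,0)=0\}.$$
A *datum* is a pair $\phi=(f,g)$, with $f$ taking values in $\operatorname{ran}\pi$ and $g$ in $\ker\pi$. We write $\phi'=(\nabla f,g)$. For $\phi\in\dot H^{1/2}\times\dot H^{-1/2}$, the variational solution $P\phi$ is the unique $u\in\mathcal Y$ with
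$$\pi u(\cdot,0)=f,\qquad \iint\langle A\nabla u,\nabla v\rangle=\langle g,v(\cdot,0)\rangle\quad(v\in V).$$
We say that $(B_\pi)_p$ holds if, for all such data,
$$\|\widetilde N\nabla P\phi\|_p\le K\|\phi'\|_{H^p}.\tag{1.2}$$
This is the Regularity problem when $\pi=I$ and the Neumann problem when $\pi=0$. We say that the Dirichlet problem $(D)_p$ holds if, with $\pi=I$,
$$\|\widetilde NPf\|_p+\|t\nabla Pf\|_{T^p}\le K\|f\|_p.\tag{1.3}$$

Our first main result is the following.

**Theorem 1.4.** *Let $A_0$ be $t$-independent and satisfy (1.1). Suppose that $L_0$ satisfies $(B_\pi)_p$ for some $p\in(\frac n{n+1},\infty)$, or $(D)_p$ for some $p\in(1,\infty)$. There is $\varepsilon_0>0$, depending only on $n,m,\lambda,\Lambda,\pi,p,K$, such that $L_1$ satisfies the same condition whenever $\|E\|_{\mathcal C}\le\varepsilon_0$. Moreover, $P_1-P_0$ satisfies (1.2), respectively (1.3), with constant $C\|E\|_{\mathcal C}$.*

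For $p$ up to slightly beyond $2$, the solutions need not be variational, and uniqueness is preserved too. Below, $p_0>2$ depends only on $n,m,\lambda,\Lambda$.

**Theorem 1.5.** *Let $A_0$ be $t$-independent, let $\frac n{n+1}<p<p_0$, and let $\|E\|_{\mathcal C}$ be small. There is an isomorphism $u_1\mapsto u_0$ from $X^p\cap\ker L_1$ onto $X^p\cap\ker L_0$ such that the tangential gradients and the conormal derivatives of $u_1$ and $u_0$ at the boundary differ in $H^p$ by at most $C\|E\|_{\mathcal C}\|u_1\|_{X^p}$.*

*Consequently, suppose each datum with $\phi'\in H^p$ is attained by exactly one $L_0$-solution in $X^p$. Then the same is true for $L_1$ once $\|E\|_{\mathcal C}$ is small enough.*

Let $\mathcal S,\mathcal D$ be the variational single and double layer potentials, and let $\widetilde N_\pm$ be the maximal functions in the two half-spaces. Let $\Lambda_\alpha$ denote $BMO$ if $\alpha=0$ and $\dot C^\alpha$ if $0<\alpha<1$.

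**Corollary 1.6.** *Let $A_0$ be $t$-independent, let $\frac n{n+1}<p<\infty$, and let $\|E\|_{\mathcal C}$ be small enough.*

*(i) Suppose that $E$ is defined, with small norm, in both half-spaces. If*
$$\|\widetilde N_\pm\nabla\mathcal Sg\|_p\lesssim\|g\|_{H^p},\qquad\|\widetilde N_\pm\nabla\mathcal Df\|_p\lesssim\|\nabla f\|_{H^p}\tag{1.7}$$
*hold for $L_0$, then they hold for $L_1$. The corresponding boundary operators differ by $O(\|E\|_{\mathcal C})$ in norm, so their invertibility is preserved.*

*(ii) Suppose that $p\le1$ and that $L_0$ satisfies $(B_I)_p$. With $\alpha=n(1/p-1)$, the variational solution of $L_1^*v=0$ with Dirichlet datum $f\in C_0^\infty$ satisfies*
$$\int_0^{\ell(Q)}\!\!\int_Qt|\nabla v|^2\lesssim|Q|^{1+2\alpha/n}\|f\|^2_{\Lambda_\alpha}\quad\text{for every cube }Q.$$

By [AS], (1.7) holds for every $t$-independent system in an open interval of exponents containing $2$. This interval extends below $1$ under De Giorgi–Nash estimates.

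The second main result answers the question of [HMM] in the negative.

**Theorem 1.8.** *Let $n\ge2$ and $m=1$. There is a complex elliptic matrix $A_0(x,t)$ satisfying $(D)_2$ with the following property. For every $\varepsilon>0$ there is an elliptic $A_1$ with $\|A_1-A_0\|_{\mathcal C}<\varepsilon$ such that $\|\widetilde NP_1f\|_p\lesssim\|f\|_p$ fails for every $1\le p\le\infty$.*

*Both matrices satisfy $|\nabla A_i|\lesssim1/t$, so both operators and their adjoints enjoy interior De Giorgi–Nash estimates.*

We now describe earlier work. For real equations, perturbation theory goes back to Fefferman, Kenig and Pipher [FKP] and to Kenig and Pipher [KP]; see also [DFM]. The Neumann theorem of [KP] assumes the solvability of a second boundary value problem. Feneuil and Li [FL] recently proved stability of the stronger Poisson–Neumann problem for real operators with $A_\infty$ elliptic measure. Mourgoglou [Mo] showed that smallness is needed for the Neumann problem, even when $A_0=I$.

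For complex systems, Auscher and Axelsson [AA] settled the case $p=2$, and Auscher and Stahlhut [AS] developed the $L^p$ theory of $L_0$ itself. Dindoš and Pipher [DP] treated the Dirichlet problem for a class of $p$-elliptic equations with Carleson regularity. Theorem 1.4 requires no information on $L_0$ beyond the single estimate being perturbed.

The reduction to a tent space bound for a Poisson problem is taken from [KP] and [HMM]. What is new is the proof of that bound. For $p\le2$ we replace pointwise estimates on the fundamental solution by cancellation, produced by a Hestenes-type reflection (Section 3). For the remaining cases we approximate local solutions by global ones (Sections 4 and 5). This uses the Lax–Malgrange duality argument [La] and compactness in the spirit of [AL]. The transfer of a solution between Fourier modes in Section 7 is inspired by the examples of Pliś [P] and Miller [Mi].

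Three questions are not settled here. We do not treat uniqueness for $p\ge p_0$. We do not know whether the square function can be omitted from the hypothesis $(D)_p$. Finally, Theorem 1.8 concerns only the Dirichlet problem.

## 2. Preliminaries

### 2.1. Notation

Let $\Delta_\rho=\Delta(0,\rho)$, $R(x,\rho)=\Delta(x,\rho)\times[0,\rho)$, $R_\rho=R(0,\rho)$ and $\Omega_\rho=\overline{\mathbb R^{n+1}_+}\setminus\overline{R_\rho}$. A superscript $\rho$ on $\widetilde N$ or $\mathcal A$ restricts the heights to $t<\rho$. The Hardy–Littlewood maximal operator is $M$. In Sections 2–6, $A_0$ is $t$-independent and is regarded as defined on $\mathbb R^{n+1}$.

Let $\Omega$ be relatively open in the closed half-space. A *solution in $\Omega$ with datum $\phi$* has finite energy in $\Omega$, satisfies $\pi u=f$ on $\Omega\cap\{t=0\}$, and satisfies the variational identity for all $v\in V$ compactly supported in $\Omega$. It is a *null solution* if $\phi=0$. Null solutions obey Caccioppoli's inequality up to the boundary.

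For $F\in L^2$, let $G_iF$ be the element of $V$ with
$$\iint\langle A_i\nabla G_iF+F,\nabla v\rangle=0\qquad(v\in V).$$

### 2.2. Tent spaces

For a dyadic cube $Q$, let $W_Q=Q\times(\ell(Q)/2,\ell(Q))$ and $F_Q=\operatorname{av}_2(F;W_Q)$. For $0<p<\infty$ we have (see [CMS] and [HMM, Section 2])
$$\|E\|_\infty\lesssim\|E\|_{\mathcal C},\qquad\|\widetilde NF\|_p\lesssim\|F\|_{T^p},\qquad\|EF\|_{T^p}\lesssim\|E\|_{\mathcal C}\|\widetilde NF\|_p,\tag{2.1}$$
$$\Big\|\sum_Q\ell(Q)(EF)_Q1_Q\Big\|_p\lesssim\|E\|_{\mathcal C}\|tF\|_{T^p}.\tag{2.2}$$

If $|y-x|<t$ and $t>\rho$, then $|\Delta(x,\rho)\cap\Delta(y,t)|\gtrsim\rho^n$. This observation and Fubini's theorem give
$$\operatorname{av}_2(F;R(x,\rho))+\sup_{|y-x|<t,\ t>\rho}F_W(y,t)\lesssim\operatorname{av}_2(\widetilde NF;\Delta(x,\rho)).\tag{2.3}$$
Likewise, the part of $\mathcal AF(x)$ coming from $t>\rho$ is $\lesssim\operatorname{av}_2(\mathcal AF;\Delta(x,\rho))$. For $\rho\le1$ these facts remain true with all heights restricted to $t<1$.

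Call $b\ge0$ an *$r$-molecule* for $Q$ if $\operatorname{av}_r(b;Q)\lesssim1$ and $\operatorname{av}_r(b;2^kQ\setminus2^{k-1}Q)\lesssim2^{-k(n+1)}$ for $k\ge1$. Then $\int b|h|\lesssim|Q|\inf_QM(|h|^{r'})^{1/r'}$. By duality, for $r$-molecules $b_Q$ and numbers $\lambda_Q\ge0$,
$$\Big\|\sum\lambda_Qb_Q\Big\|_p\lesssim\Big\|\sum\lambda_Q1_Q\Big\|_p,\qquad1\le p<r.\tag{2.4}$$

**Lemma 2.5.** *Let $F\mapsto h_F\ge0$ be sublinear and bounded from $T^2$ to $L^2$. Suppose that for some $r>2$ and $C\ge1$,*
$$\operatorname{av}_r(h_F;\Delta(x,\rho))\lesssim\operatorname{av}_2(h_F;\Delta(x,C\rho))\quad\text{whenever }F=0\text{ on }R(x,C\rho).$$
*Then $\|h_F\|_p\lesssim\|F\|_{T^p}$ for $2<p<r$ and compactly supported $F\in L^2$.*

*Proof.* Let $\mathcal CF$ be the Carleson functional of [CMS], so that $\|\mathcal CF\|_p\approx\|F\|_{T^p}$ for $p>2$. Given $\Delta=\Delta(x,\rho)$, put $F_1=F1_{R(x,C\rho)}$ and $F_2=F-F_1$. Then $h_F\le h_{F_1}+h_{F_2}$, and
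$$\operatorname{av}_2(h_{F_1};C\Delta)\lesssim\inf_\Delta\mathcal CF,\qquad\operatorname{av}_r(h_{F_2};\Delta)\lesssim\inf_\Delta\big(M(h_F^2)^{1/2}+\mathcal CF\big).$$
By the good-$\lambda$ theorem of [Sh] and [AM, Theorem 3.1], these bounds on all balls, together with $h_F\in L^2$, imply $\|h_F\|_p\lesssim\|\mathcal CF\|_p$. ∎

### 2.3. Estimates for solutions and layer potentials

If $L_0w=0$, then $L_0\partial_tw=0$. Caccioppoli's inequality on $k$ nested balls therefore gives
$$\|\nabla\partial_t^kw\|_{L^2(B(X,\rho))}\le(Ck/\rho)^k\|\nabla w\|_{L^2(B(X,2\rho))}.\tag{2.6}$$

**Lemma 2.7.** *(i) There is $p_0>2$ such that every solution of $L_0w=0$ in $B=\Delta_{4\rho}\times(-4\rho,4\rho)$ satisfies*
$$\operatorname{av}_{p_0}(\widetilde N^\rho_\pm\nabla w;\Delta_\rho)\lesssim\operatorname{av}_2(\nabla w;B).$$

*(ii) Let $U\subset\mathbb R^n$ be open. A solution in $U\times(0,\tau)$, of finite energy, whose trace and conormal derivative vanish on $U$ is zero.*

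*Proof.* (i) Apply Meyers' estimate to $w$ and to $\partial_tw$, and then Sobolev's inequality in $t$. This bounds $h=1_{\Delta_{3\rho}}\sup_{|t|<2\rho}|\nabla w|$ in $L^{p_0}$. On $\Delta_\rho$ we have $\widetilde N_\pm^\rho\nabla w\lesssim M(h^2)^{1/2}$.

(ii) The extension by zero is a solution in $U\times(-\infty,\tau)$. By (2.6) it is real analytic in $t$, with values in $L^2_{loc}(U)$. ∎

**Lemma 2.8** ([HMM, Section 7.1]). *Let $\frac n{n+1}<p<\infty$. If $\operatorname{div}\Theta=0$ in $\mathbb R^{n+1}_+$, then the normal trace of $\Theta$ has $H^p$ norm $\lesssim\|\widetilde N\Theta\|_p$. If $u\in X^p$, then $\|\nabla_xu(\cdot,0)\|_{H^p}\lesssim\|u\|_{X^p}$.*

The argument in [HMM] is written for $\Theta=A\nabla u$, but uses only $\operatorname{div}\Theta=0$. It bounds the smooth maximal function of the trace pointwise by $M((\widetilde N\Theta)^{n/(n+1)})^{(n+1)/n}$, so it covers all these $p$.

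The one deep result we import is the $L^2$ theory of $t$-independent systems, which rests on the solution of the Kato problem. By [R] and [AS], every such system satisfies (1.7) with $p=2$, as well as
$$\|t\nabla\mathcal S(\operatorname{div}_xh)\|_{T^2}\lesssim\|h\|_2,\qquad\|t\nabla\mathcal Df\|_{T^2}\lesssim\|f\|_2.\tag{2.9}$$
The following consequence is essentially in [AA].

**Proposition 2.10.** *Let $F\in L^2(\mathbb R^{n+1})$, and let $w$ be the finite energy solution of $\operatorname{div}(A_0\nabla w+F)=0$ in $\mathbb R^{n+1}$. Then*
$$\|\widetilde N_\pm\nabla w\|_2^2\lesssim\iint|F|^2\,\frac{dx\,dt}{|t|}.$$

*Proof.* By symmetry and density, assume that $F$ has compact support in $\mathbb R^{n+1}_+$. The maps sending $F$ to the tangential gradient and to the conormal derivative of $w$ on $\{t=0\}$ are adjoint to the two operators in (2.9) for $L_0^*$. Hence these traces have $L^2$ norm $\lesssim\|F\|_{T^2}$. Green's formula in the lower half-space and (1.7) then bound $\widetilde N_-\nabla w$.

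By (2.1), it remains to bound $\nabla w(x,t)-(\nabla w)(x,-t)$ in $T^2$. Let $F_j=F1_{\{2^j<t\le2^{j+1}\}}$ have potential $w_j$, and put $\alpha_j=\|F_j\|_{T^2}$. Then $\|\nabla w_j\|_2\lesssim2^{j/2}\alpha_j$. On the slab $2^i<t\le2^{i+1}$, the contribution of $w_j$ therefore has $T^2$ norm $\lesssim2^{(j-i)/2}\alpha_j$. If $i\le j-3$, then by (2.6) this norm is also at most
$$C2^i\sup_{|s|\le2^{j-2}}\|\partial_s\nabla w_j(\cdot,s)\|_2\lesssim2^{i-j}\alpha_j.$$
Schur's test completes the proof. ∎

## 3. The first main estimate: a right inverse for $L_0$

**Proposition 3.1.** *There is a linear operator $\mathcal G$, bounded from $L^2$ to $\mathcal Y$ and from $T^p$ to $X^p$ for $\frac12<p<p_0$, such that $\operatorname{div}(A_0\nabla\mathcal GF+F)=0$ in $\mathbb R^{n+1}_+$.*

*Proof.* Let $N=2n$, and choose $c_1,\dots,c_N$ with $\sum_jc_j(-j)^k=-1$ for $0\le k<N$. Extend $F$ to $\mathbb R^{n+1}$ by
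$$\mathcal EF(x,t)=\sum_{j=1}^N\frac{c_j}jF(x,-t/j),\qquad t<0.$$
Let $w$ solve $\operatorname{div}(A_0\nabla w+\mathcal EF)=0$ in $\mathbb R^{n+1}$, and let $\mathcal GF$ be its restriction to $\mathbb R^{n+1}_+$. The energy bound is clear, and the case $p=2$ is Proposition 2.10.

Let $\frac12<p\le1$. By the atomic decomposition [CMS] and rescaling, we may assume that $F$ is supported in $R_1$ and $\|F\|_{T^2}\le1$. Our choice of the $c_j$ gives
$$\int_{\mathbb R}t^k\mathcal EF(x,t)\,dt=0,\qquad0\le k<N.$$
Thus $\mathcal EF=\partial_t^NH$, where $H$ is supported in $\Delta_1\times[-N,1]$ and $\|H\|_2\lesssim1$. Since $L_0$ commutes with $\partial_t$, we have $w=\partial_t^Nw_H$, where $w_H$ is the potential of $H$. By (2.6),
$$\|\nabla w\|_{L^2(\{|X|>\rho\})}\lesssim\rho^{-N}\qquad\text{for large }\rho.$$
Use Lemma 2.7(i) for heights below $c\rho$, and this bound directly for larger heights. We obtain
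$$\operatorname{av}_2(\widetilde N\nabla w;\Delta_{2\rho}\setminus\Delta_\rho)\lesssim\rho^{-N}.$$
Since $Np>n$, this and the case $p=2$ give $\|\widetilde N\nabla w\|_p\lesssim1$. Tent space interpolation [CMS] covers $1<p<2$.

For $2<p<p_0$, apply Lemma 2.5 to $h_F=\widetilde N_+\nabla w+\widetilde N_-\nabla w$. If $F$ vanishes on $R(x,C\rho)$, then $\mathcal EF$ vanishes on that box and on its reflection. The hypothesis of the lemma thus follows from Lemma 2.7(i) and (2.3). ∎

**Corollary 3.2.** *If $L_0$ satisfies $(B_\pi)_p$ with $\frac n{n+1}<p\le2$, then*
$$\|\widetilde N\nabla G_0F\|_p\lesssim\|F\|_{T^p},\qquad F\in L^2\cap T^p.\tag{3.3}$$

*Proof.* Let $f=\pi\mathcal GF(\cdot,0)$, and let $g$ be $I-\pi$ applied to the outward normal trace of $A_0\nabla\mathcal GF+F$. Then $G_0F=\mathcal GF-P_0(f,g)$. By Lemma 2.8, (2.1) and Proposition 3.1, $\|(\nabla f,g)\|_{H^p}\lesssim\|F\|_{T^p}$. ∎

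## 4. The second main estimate: approximation by global solutions

In this section $P=P_0$, and no solvability is assumed.

**Lemma 4.1.** *(a) There are $c,C_0>0$, and for each $\tau\ge10$ a constant $C_\tau$, with the following property. If $z$ is a null solution in $U_\tau=\Delta_6\times[0,\tau)$ with $\|\nabla z\|_{L^2(U_\tau)}\le1$, then there is a smooth datum $\phi$, supported in $\Delta_{C_\tau}\setminus\overline{\Delta_5}$, such that*
$$\|\phi'\|_\infty\le C_\tau,\qquad\|\nabla(z-P\phi)\|_{L^2(R_4)}\le C_0e^{-c\tau}.$$

*(b) For each $\epsilon>0$ there is $C_\epsilon$ with the following property. If $z\in\mathcal Y$ is a null solution in $\Omega_1$ with $\|\nabla z\|_{L^2(\Omega_1)}\le1$, then there is a smooth datum $\phi$, supported in $\Delta_3$, such that*
$$\|\phi'\|_\infty\le C_\epsilon,\qquad\|\nabla(z-P\phi)\|_{L^2(\Omega_4)}\le\epsilon.$$

*The constants depend on $A_0$ only through $\lambda,\Lambda$.*

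*Proof.* **Step I: duality.** Let $U\subset\mathbb R^n$ be open. Let $h\in L^2$ have bounded support and be orthogonal to $P\phi$ for all $\phi\in C_0^\infty(U)$. Define $v\in V$ by
$$\iint\langle A_0\nabla\psi,\nabla v\rangle=\iint\langle\psi,h\rangle,\qquad\psi\in V.\tag{4.2}$$
Taking $\psi=P(0,g)$ gives $\langle g,v(\cdot,0)\rangle=0$. Hence the whole trace of $v$ vanishes on $U$.

Both sides of (4.2) vanish for $\psi=P(f,0)$, $f\in C_0^\infty(U)$. So (4.2) extends to all $\psi\in C_0^\infty(U\times\mathbb R)$; that is, the conormal derivative of $v$ vanishes on $U$. By Lemma 2.7(ii) for $L_0^*$, we conclude that $v=0$ in every cylinder $U\times(0,s)$ in which $h=0$.

**Step II: part (a) for fixed $A_0$ and $z$.** Subtracting a constant in $\ker\pi$, assume that $\|z\|_{L^2(U_\tau)}\lesssim\tau$. Take $U=\mathbb R^n\setminus\overline{\Delta_5}$, and let $h$ be as above, supported in $R_5$, with $\|h\|_2=1$. Then $\|\nabla v\|_2\lesssim1$, and $v$ is supported in $\overline{\Delta_5}\times[0,\infty)$.

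For $s\ge5$, Caccioppoli's inequality and Poincaré's inequality on horizontal slices give
$$\iint_{t>s+1}|\nabla v|^2\le C\iint_{s<t<s+1}|\nabla v|^2.$$
Thus the $W^{1,2}$ norm of $v$ on $\{t>s\}$ decays exponentially in $s$.

Let $\eta$ be a cutoff supported in $U_\tau$ and equal to $1$ near $\overline{\Delta_5}\times[0,\tau-2]$. Use $\psi=\eta z$ in (4.2), and subtract the equation for $z$ tested against $\eta v$. Only terms containing $\nabla\eta$ remain, and they live in $\{t\ge\tau-2\}$. So $|\iint\langle z,h\rangle|\lesssim e^{-c\tau}$ for some $c>0$. It follows that there is $\phi\in C_0^\infty(U)$ with
$$\|z-P\phi\|_{L^2(R_5)}<C'e^{-c\tau}.\tag{4.3}$$

**Step III: part (b) for fixed $A_0$ and $z$.** Take $U=\Delta_3$, and let $h$ be as in Step I, supported in $R_4\setminus R_3$. Then $v=0$ in $R_3$. Let $\eta$ vanish near $\overline{R_1}$ and equal $1$ outside $R_2$. Using $\psi=\eta z$ in (4.2), we get
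$$\iint\langle z,h\rangle=\iint\langle A_0\nabla z,\nabla v\rangle=0.$$
Hence for any $\epsilon'>0$ there is $\phi\in C_0^\infty(\Delta_3)$ with
$$\|z-P\phi\|_{L^2(R_4\setminus R_3)}<\epsilon'.\tag{4.4}$$
Caccioppoli's inequality turns (4.3) and (4.4) into the stated gradient bounds.

**Step IV: uniform control of $\phi$.** We use the compactness theorem for $H$-convergence [MT], whose div–curl proof applies equally to systems. Consider the class of matrices with $\operatorname{Re}A\ge\lambda$ and $\operatorname{Re}A^{-1}\ge\lambda/\Lambda^2$, which contains those satisfying (1.1). Every sequence $A^{(k)}$ in this class has a subsequence with an $H$-limit $\bar A$ in the class. In particular, if $L^{(k)}u_k=0$ and $u_k\rightharpoonup u$ in $W^{1,2}$ of an open set, then $A^{(k)}\nabla u_k\rightharpoonup\bar A\nabla u$ there. The $H$-limit is unique and commutes with translations. So $\bar A$ is $t$-independent if the $A^{(k)}$ are.

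Choose $c,C'$ in Step II to work for all $t$-independent matrices in this class. Suppose that, for a fixed $\tau$ or $\epsilon$, the lemma fails with constant $k$ for a pair $A^{(k)},z_k$. Normalize $z_k$ as in Step II in case (a); in case (b), Sobolev's inequality on $\Omega_1$ controls $z_k$.

Along a subsequence, $z_k$ converges weakly to a null solution $z$ for $\bar A$. Choose $\phi$ satisfying (4.3) or (4.4) for $\bar A$ and $z$. The solutions $P^{(k)}\phi$ are bounded in $\mathcal Y$, and every weak limit is the variational solution for $\bar A$. By Rellich's theorem, the same $\phi$ satisfies (4.3) or (4.4) for $A^{(k)},z_k$ when $k$ is large. Caccioppoli's inequality now gives a contradiction. ∎

**Corollary 4.5.** *Let $N\ge n+1$, and let $z\in\mathcal Y$ be a null solution in $\Omega_1$ with $\|\nabla z\|_2\le1$. Then $z=P\phi+\psi$, where*
$$|f(x)|+|\phi'(x)|\lesssim_N(1+|x|)^{-N},\qquad\|\nabla\psi\|_2\lesssim_N1,\qquad\|\nabla\psi\|_{L^2(\Omega_\rho)}\lesssim_N\rho^{-N}\quad(\rho\ge1).$$

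*Proof.* Apply Lemma 4.1(b) at the scales $4^k$, $k\ge0$, with $\epsilon=4^{-N-2}$. Starting from $z_0=z$, this gives $z_{k+1}=z_k-P\phi_k$, where $z_k$ is null in $\Omega_{4^k}$ and has energy norm at most $\epsilon^k$ there. The datum $\phi_k$ is supported in $\Delta_{4^{k+1}}$, and $\|\phi_k'\|_\infty+\|\nabla P\phi_k\|_2\lesssim\epsilon^k$. Put $\phi=\sum\phi_k$, so that $\psi=z_k-\sum_{j\ge k}P\phi_j$ for every $k$. ∎

## 5. The third main estimate: localization

In this section $P=P_0$, and we are in one of two cases.

- **Case B:** $L_0$ satisfies $(B_\pi)_p$ with $p>2$. Put $\mathcal Mu=\widetilde N\nabla u$ and $\gamma=0$.
- **Case D:** $L_0$ satisfies $(D)_p$ with $1<p<\infty$. Put $\mathcal Mu=\widetilde Nu+\mathcal A(t\nabla u)$ and $\gamma=1$.

These hypotheses are preserved when $A_0$ is translated or dilated.

**Lemma 5.1.** *There is $r>\max(p,2)$ such that every solution $u$ in $R_8$ with datum $\phi$ satisfies*
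$$\|\mathcal M^1u\|_{L^r(\Delta_1)}\lesssim\|\nabla u\|_{L^2(R_8)}+[\phi],\qquad[\phi]:=\|\,|f|+|\phi'|\,\|_{L^\infty(\Delta_8)}.$$

*Proof.* **Step I: null solutions, $p>2$.** Let $\mathcal M^1_\delta$ involve only the heights $\delta<t<1$. Let $K_\delta<\infty$ be the best constant in
$$\|\mathcal M_\delta^1z\|_{L^p(\Delta_1)}\le K_\delta\|\nabla z\|_{L^2(R_4)},$$
taken over all translates and dilates of $L_0$ and all their null solutions $z$ in $R_4$.

Take such a $z$ with energy norm $1$. Cover $\Delta_1$ by $C\tau^n$ balls $\Delta(y,1/\tau)$ with $y\in\Delta_1$. For each ball, apply Lemma 4.1(a) in the cylinder $\Delta(y,6/\tau)\times[0,1)$. We get $z=P\phi+z'$, where $z'$ is null in $R(y,4/\tau)$ with energy norm at most $C_0e^{-c\tau}$ there. By the solvability hypothesis, $\|\mathcal MP\phi\|_p\le C(\tau)$.

Estimate $z'$ by the rescaled definition of $K_\delta$. The heights $t\ge1/\tau$ contribute at most $C(\tau)$. Summing over the balls gives
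$$K_\delta\le C(\tau)+C\tau^Ce^{-c\tau}K_\delta.$$
Fixing $\tau$ large shows that $K_\delta$ is bounded independently of $\delta$. Now let $\delta\to0$.

**Step II: general data and self-improvement, $p>2$.** Let $x\in\Delta_2$ and $\rho\le1$. Let $\chi$ be a cutoff equal to $1$ on $\Delta(x,4\rho)$ and supported in $\Delta(x,5\rho)$. Then
$$u-f(x)-P\big(\chi(f-f(x)),\chi g\big)$$
is null in $R(x,4\rho)$. Step I and the solvability hypothesis give
$$\operatorname{av}_p(\mathcal M^\rho u;\Delta(x,\rho))\lesssim\rho^\gamma\operatorname{av}_2(\nabla u;R(x,5\rho))+[\phi].\tag{5.2}$$

Put $h=\mathcal M^1u+[\phi]$, and suppose that $\rho\le1/6$ and $\Delta(x,6\rho)\subset\Delta_2$. By (2.3), preceded in Case D by the boundary Caccioppoli inequality, the right side of (5.2) is $\lesssim\operatorname{av}_2(h;\Delta(x,6\rho))$. The contribution of the heights $t>\rho$ to $h$ has the same bound. Therefore
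$$\operatorname{av}_p(h;\Delta(x,\rho))\lesssim\operatorname{av}_2(h;\Delta(x,6\rho)).$$
Gehring's lemma gives $\|h\|_{L^r(\Delta_1)}\lesssim\|h\|_{L^p(\Delta_2)}$ for some $r>p$. We conclude by (5.2) with $\rho=1$.

**Step III: Case D with $p\le2$.** Normalize $\|\nabla u\|_{L^2(R_8)}\le1$. Poincaré's inequality in $t$, applied to $u-f$, shows that $\mathcal M^1u\lesssim[\phi]+\sum_{j\ge0}e_j$ on $\Delta_1$, where
$$e_j(x)=2^{j(n-1)/2}\|\nabla u\|_{L^2(R(x,2^{1-j}))}.$$
On $\Delta_1$ we have $\|e_j\|_2\lesssim2^{-j/2}$ and $\|e_j\|_\infty\lesssim2^{j(n-1)/2}$. The series therefore converges in $L^r$ for $2<r<2n/(n-1)$. ∎

**Corollary 5.3.** *In Corollary 4.5, with $N$ large, we have*
$$\|\mathcal M\psi\|_{L^r(\{|x|>\rho\})}\lesssim\rho^{-n-1},\qquad\rho\ge100.$$
*If $z$ is also null in a slab $\{0\le t<c\}$, then in addition $\|\mathcal M\psi\|_r\lesssim_c1$.*

*Proof.* In $\Omega_1$, the function $\psi$ is a solution with datum $-\phi$. Near a point with $|x|=\rho$, use Lemma 5.1 at scale $\rho/20$. For heights $t>\rho/20$, use the energy decay of $\psi$ and Sobolev's inequality on $\Omega_{t/2}$. Rescaling costs only a fixed power of $\rho$, which is absorbed by taking $N$ large. For the last assertion, use Lemma 5.1 also at a fixed small scale. ∎

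**Proposition 5.4.** *In Case B, $L_0$ satisfies $(B_\pi)_2$, and (3.3) holds with exponent $p$.*

*Proof.* Let $s=2n/(n+1)$. By Sobolev embedding, $\|\nabla P\phi\|_2\lesssim\|\phi'\|_s$. We first show that $\phi'\mapsto\widetilde N\nabla P\phi$ is of weak type $(s,s)$. We may treat $f$ and $g$ separately.

Given $\alpha>0$, apply the Calderón–Zygmund decomposition, using its Sobolev version from [A] for $f$. It gives $\phi=\phi_0+\sum b_j$, with $b_j$ supported in cubes $Q_j$ of bounded overlap, and
$$|\phi_0'|\lesssim\alpha,\qquad\|b_j'\|_s^s\lesssim\alpha^s|Q_j|,\qquad\sum|Q_j|\lesssim\alpha^{-s}\|\phi'\|_s^s.$$
The solution $Pb_j$ is null outside a Carleson box of size comparable to $\ell(Q_j)$, and its energy norm is $\lesssim\alpha\ell(Q_j)^{(n+1)/2}$. Corollaries 4.5 and 5.3, rescaled, give $Pb_j=P\phi_j+\psi_j$ with
$$|\phi_j'(x)|\lesssim\alpha\Big(1+\frac{\operatorname{dist}(x,Q_j)}{\ell(Q_j)}\Big)^{-n-1},\qquad\int_{\mathbb R^n\setminus CQ_j}\widetilde N\nabla\psi_j\lesssim\alpha|Q_j|.$$
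All the series converge in energy. By (2.4),
$$\Big\|\phi_0'+\sum\phi_j'\Big\|_p^p\lesssim\alpha^{p-s}\|\phi'\|_s^s.$$
Apply $(B_\pi)_p$ to $\phi_0+\sum\phi_j$, and Chebyshev's inequality to $\sum\widetilde N\nabla\psi_j$ outside $\bigcup CQ_j$. This yields
$$|\{\widetilde N\nabla P\phi>\alpha\}|\lesssim\alpha^{-s}\|\phi'\|_s^s.$$

Write $f=(-\Delta)^{-1/2}h$ and apply the Marcinkiewicz theorem to $(h,g)\in L^s\cap L^p$. By density and Fatou's lemma, $(B_\pi)_2$ follows.

Corollary 3.2 now shows that $h_F=\widetilde N\nabla G_0F$ is bounded from $T^2$ to $L^2$. If $F$ vanishes on $R(x,8\rho)$, then $G_0F$ is null there. So Lemma 5.1 and (2.3) verify the hypothesis of Lemma 2.5, with $r>p$. This proves (3.3) for compactly supported $F$, and Fatou's lemma gives the general case. ∎

**Proposition 5.5.** *In Case D, every $F\in L^2$ satisfies*
$$\|\mathcal MG_0F\|_p\lesssim\Big\|\sum_Q\ell(Q)F_Q1_Q\Big\|_p.$$

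*Proof.* By Fatou's lemma we may assume that $F$ is supported in finitely many $W_Q$. The function $G_0(F1_{W_Q})$ has energy norm $\lesssim F_Q\ell(Q)^{(n+1)/2}$ and is null outside $\overline{W_Q}$. Corollaries 4.5 and 5.3, rescaled, give
$$G_0(F1_{W_Q})=\ell(Q)F_Q\,(Pf_Q+\psi_Q),$$
where $|f_Q|$ and $\mathcal M\psi_Q$ are $r$-molecules for $Q$. Apply $(D)_p$ to $\sum\ell(Q)F_Qf_Q$, and use (2.4) for both families of molecules. ∎

## 6. The proofs of Theorems 1.4 and 1.5

*Proof of Theorem 1.4.* Put $u_0=P_0\phi$ and $u_{k+1}=G_0(E\nabla u_k)$. Since $\|E\|_\infty$ is small, $\sum u_k$ converges in $\mathcal Y$, and its sum is $P_1\phi$.

Under $(B_\pi)_p$, estimate (3.3) holds by Corollary 3.2 if $p\le2$ and by Proposition 5.4 if $p>2$. With (2.1), it gives
$$\|u_{k+1}\|_{X^p}\le C\|E\|_{\mathcal C}\|u_k\|_{X^p}.$$
Under $(D)_p$, Proposition 5.5 and (2.2) give
$$\|\mathcal Mu_{k+1}\|_p\le C\|E\|_{\mathcal C}\|\mathcal Mu_k\|_p.$$
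Summing the geometric series proves both assertions. ∎

*Proof of Theorem 1.5.* By Proposition 3.1 and (2.1), the map $u\mapsto u-\mathcal G(E\nabla u)$ differs from the identity on $X^p$ by $O(\|E\|_{\mathcal C})$. It is therefore invertible. If it sends $u_1$ to $u_0$, then $L_0u_0=L_1u_1$, so it maps one kernel onto the other.

For solutions, the field
$$A_1\nabla u_1-A_0\nabla u_0=A_0\nabla(u_1-u_0)+E\nabla u_1\tag{6.1}$$
is divergence free. Lemma 2.8, applied to (6.1) and to $u_1-u_0$, compares the boundary values. The last assertion follows because a small perturbation of an isomorphism of quasi-Banach spaces is an isomorphism. ∎

*Proof of Corollary 1.6.* (i) Replace a function $u$ on $\mathbb R^{n+1}$ by the pair $(u(x,t),u(x,-t))$, $t>0$. This gives a system of size $2m$ with matrix $A(x,t)\oplus JA(x,-t)J$, where $J$ changes the sign of the vertical component. Let $\pi$ be the projection onto $\{(\xi,-\xi)\}$.

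Up to normalization, $P(0,g)$ is the single layer potential and $P(f,0)$ is the double layer potential. Thus (1.7) is $(B_\pi)_p$, and Theorem 1.4 applies. Lemma 2.8 and (6.1) compare the boundary operators.

(ii) Starting the above series from $G_0F$ shows that $G_1$ satisfies (3.3). Now $\iint\langle F,\nabla v\rangle$ equals the pairing of $f$ with the normal trace of $A_1\nabla G_1F+F$. By Lemma 2.8 it is $O(\|F\|_{T^p}\|f\|_{\Lambda_\alpha})$. Take for $F$ a $T^p$ atom adapted to $Q$. ∎

## 7. The proof of Theorem 1.8

Here $m=1$ and $e_t$ is the vertical unit vector. A subscript $x$ or $t$ on a vector denotes its horizontal or vertical part, and $\xi\cdot\eta$ is the bilinear product.

### 7.1. The operator

Fix a smooth real function $\varrho$, compactly supported in $(-1,1)$, with $\sum_{j\in\mathbb Z}\varrho(s+j)^2=1$. Put $r_j(t)=\varrho(j+\log t/\log\mu)$, where the integer $\mu$ is so large that $\sum|tr_j'|^2\le1/16$. At each $t$, at most two consecutive $r_j$ are nonzero, and for these $\mu^{-1}<\mu^jt<\mu$.

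Let $d_j=e_1$ for even $j$ and $d_j=e_2$ for odd $j$. Define
$$\zeta_j=t^{-i/4}r_j,\qquad Y_j=\exp(i\mu^jx\cdot d_j),\qquad Z=\sum_j\zeta_jY_j,$$
$$\sigma=\partial_tZ\,e_t+\sum_ji\mu^{-j}\Big(\zeta_j''Y_j-2\zeta_j\bar\zeta_j'\sum_{l=j\pm1}\zeta_l'Y_l\Big)d_j.$$
Since $d_{j\pm1}\perp d_j$, we have $\operatorname{div}\sigma=0$. Also $|Z|\lesssim1$, $|\nabla_xZ|\approx1/t$ and $|\nabla Z|+|\sigma|\lesssim1/t$.

Let $j$ and $l=j+1$ be the active indices, and put $w=\zeta_l'Y_l\overline{\zeta_j'Y_j}$. Expanding, we find
$$\langle\sigma,\nabla Z\rangle=(\zeta_j'\bar\zeta_j+\zeta_l'\bar\zeta_l)'+(r_l^2-r_j^2)(w-\bar w).$$
The first term equals $i/(4t^2)$. The second is purely imaginary, with modulus at most $|\zeta_j'|^2+|\zeta_l'|^2\le1/(8t^2)$. Hence
$$\langle\sigma,\nabla Z\rangle=i\kappa,\qquad\kappa\ge1/(8t^2).\tag{7.1}$$

For $\xi\in\mathbb C^{n+1}$, set $\alpha(\xi)=\langle\xi_x,\nabla_xZ\rangle/|\nabla_xZ|^2$ and $\tilde\xi=\xi-\alpha(\xi)\nabla Z$. Define a matrix $A$ by
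$$\langle A\xi,\eta\rangle=\alpha(\xi)\langle\sigma,\eta\rangle-\overline{\alpha(\eta)}\langle\tilde\xi,\sigma\rangle+\langle\tilde\xi,\tilde\eta\rangle.$$
It is smooth, with $|\nabla^kA|\lesssim_kt^{-k}$. It is invariant under dilation by $\mu^2$, and it is periodic in $x$ on each compact range of $t$. Using (7.1), one checks that
$$A\nabla Z=\sigma,\qquad A^*\nabla Z=-\sigma,\qquad A^*e_t=e_t,\tag{7.2}$$
$$\langle A\xi,\xi\rangle=|\tilde\xi|^2+i\kappa|\alpha(\xi)|^2+2i\operatorname{Im}\big(\alpha(\xi)\langle\sigma,\tilde\xi\rangle\big).\tag{7.3}$$
Since $|\xi|\approx|\tilde\xi|+|\alpha(\xi)|/t$, the matrix $A_0=(1-i\theta)A$ satisfies (1.1) for small $\theta>0$. It has the same solutions as $A$.

By (7.2), $Z$ solves $L_0Z=0$. Moreover, $A^*\nabla(tZ)=Ze_t-t\sigma$ is divergence free, so $tZ$ is an adjoint solution.

### 7.2. The operator $L_0$ satisfies $(D)_2$

Let $u=P_0f$ with $f\in L^2\cap\dot H^{1/2}$, normalized by $\|f\|_2=1$.

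**Step I: convexity.** Put $I(t)=\frac12\|u(\cdot,t)\|_2^2$. Since $\partial_tu\in L^2$, we have $I(t)=o(t)$ as $t\to\infty$. Testing the equation against $\chi(t)u$ and using (7.2) and (7.3), we get $I''=\int|\widetilde{\nabla u}|^2dx\ge0$. Thus $I$ is nonincreasing, and
$$\sup_t\|u(\cdot,t)\|_2\le1,\qquad\iint t\,|\widetilde{\nabla u}|^2\le\tfrac12.\tag{7.4}$$

**Step II: rigidity.** For a ball $B$, put $\operatorname{osc}(B)=\inf_{c\in\mathbb C}\|\nabla u-c\nabla Z\|_{L^2(B)}$. We claim that for each $\epsilon>0$, every solution $u$ and every ball $B=B((x,t),t/8)$ satisfy
$$\operatorname{osc}(B)\le\epsilon\operatorname{osc}(2B)+C_\epsilon\|\widetilde{\nabla u}\|_{L^2(2B)}.\tag{7.5}$$

Suppose not. By the symmetries of $A$, we may assume that the offending balls converge. Subtract $a+cZ$ from the offending solutions and normalize $\operatorname{osc}(2B)=1$. Interior regularity then produces a smooth limit solution $u_\infty$ on $2B$ with $\nabla u_\infty=\alpha\nabla Z$ and $\operatorname{osc}(B)\ge\epsilon$.

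Taking the curl shows that $\nabla\alpha$ is parallel to $\nabla Z$, and the equation gives $\sigma\cdot\nabla\alpha=0$. Hence $\nabla\alpha=0$ wherever $\sigma\cdot\nabla Z\ne0$. For each $t$, the function $\sigma\cdot\nabla Z$ is a trigonometric polynomial in $x$. Its $Y_j^2$ coefficient is $-\zeta_j^2(\log\zeta_j)''$, which is nonzero when $\zeta_j\ne0$ because $\operatorname{Im}(\log\zeta_j)''=1/(4t^2)$. So $\sigma\cdot\nabla Z\ne0$ on a dense set, and $\alpha$ is constant. This contradicts $\operatorname{osc}(B)\ge\epsilon$ and proves (7.5).

Choose a boundedly overlapping family of such balls whose halves cover $\mathbb R^{n+1}_+$, and let $t_B$ be the height of the center of $B$. As $|\nabla Z|\approx1/t$, the best constants $c$ for overlapping balls are comparable up to their oscillations. So $\operatorname{osc}(2B)$ is bounded by a constant times the sum of $\operatorname{osc}(B')$ over boundedly many neighbors $B'$.

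Square (7.5), multiply by $t_B$, and sum over $t_B\le2$. The sum is finite because $u$ has finite energy. Balls with $t_B\approx1$ contribute $O(1)$, by (7.4) and Caccioppoli's inequality. Absorbing the $\epsilon$ term gives
$$\sum_{t_B\le2}t_B\operatorname{osc}(B)^2\lesssim1.$$
Poincaré's inequality and a partition of unity now provide smooth functions $a,c$ on $\{0<t<1\}$ such that
$$e:=|u-a-cZ|+t|\nabla u-c\nabla Z|+t|\nabla a|+t|\nabla c|\quad\text{satisfies}\quad\int_0^1\!\!\int e^2\,\frac{dx\,dt}t\lesssim1.\tag{7.6}$$

**Step III: the square function.** Since $tZ$ is an adjoint solution, the field
$$\mathcal J=t\bar ZA\nabla u+u\,(t\bar\sigma-\bar Ze_t)$$
is divergence free. By (7.6), $\mathcal J=a\mathcal J_1+c\mathcal J_2+O(e)$, where
$$\mathcal J_1=t\bar\sigma-\bar Ze_t,\qquad\mathcal J_2=2t\operatorname{Re}(\bar Z\sigma)-|Z|^2e_t.$$
For each $t$, these are trigonometric polynomials in $x$, with boundedly many terms and bounded coefficients. Their nonzero frequencies have modulus at least $1/(\mu t)$. Their means are $0$ and $(\beta(t),-1)$ respectively, with $\beta$ bounded.

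Take the Fourier transform in $x$, and consider the region $\Gamma=\{(\eta,t):t<1,\ 2\mu t|\eta|\le1\}$. On $\Gamma$, the oscillating terms involve only frequencies of $a$ and $c$ of modulus at least $1/(2\mu t)$, and these are controlled by $t\nabla a$ and $t\nabla c$. Thus
$$\widehat{\mathcal J}=\hat c\,(\beta,-1)+q\quad\text{on }\Gamma,\qquad\iint_\Gamma|q|^2\,\frac{d\eta\,dt}t\lesssim1.$$

Let $y$ be the vertical component of $\widehat{\mathcal J}$, that is, the transform of $t\bar Z\partial_tu+u(t\partial_t\bar Z-\bar Z)$. As $t\to0$, we have $u(\cdot,t)\to f$ in $L^2$, the frequencies of $Z$ tend to infinity, and $t\|\partial_tu(\cdot,t)\|_2\to0$ along a sequence. So $y\to0$ in $L^2_{loc}(d\eta)$ along that sequence. The equation $\operatorname{div}\mathcal J=0$ then gives
$$|y(\eta,t)|\lesssim|\eta|\int_0^t(|y|+|q|)(\eta,s)\,ds\quad\text{on }\Gamma.$$
By Gronwall's inequality, $|y|\lesssim t^{-1}\int_0^t|q|\,ds$. Hardy's inequality bounds $y$, and hence $\hat c$, in $L^2(\Gamma;d\eta\,dt/t)$. Off $\Gamma$, the function $\hat c$ is controlled by the transform of $t\nabla_xc$.

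Since $t|\nabla u|\lesssim|c|+e$, we obtain $\int_0^1\!\int t|\nabla u|^2\lesssim1$. By dilation invariance, $\|t\nabla u\|_{T^2}\lesssim1$.

**Step IV: the maximal function.** By (7.2), $\partial_t^2u=-\operatorname{div}_x(A\nabla u)_x$. Let $\varphi_t$ be a standard mollifier supported in $\Delta_t$, and put $U(s)=\varphi_t*u(\cdot,s)(y)$. Then
$$|U''(s)|\lesssim t^{-1}\operatorname{av}_1(\nabla u(\cdot,s);\Delta(y,t)),\qquad U(s)=U(0)+sU'(s)-\int_0^ss'U''(s')\,ds'.$$
Average over $s\in(t/2,3t/2)$ and use Poincaré's inequality on $W(y,t)$. This gives
$$\widetilde Nu\lesssim Mf+M(\widetilde N(t\nabla u))\quad\text{a.e.}$$
By (2.1) and Step III, $\|\widetilde Nu\|_2\lesssim1$. So $(D)_2$ holds.

### 7.3. The perturbation

We first amplify the adjoint solution $tZ$ slowly as $t\to0$. We then give it a conormal derivative with unbounded Fourier coefficients.

For small $\delta>0$, let $\rho(t)=(1+\log(1+1/t))^\delta$. Choose $t_j\le1$, $j\ge1$, with $t_{j+1}\le t_j/2$, decreasing so fast that
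$$\gamma_j:=\delta2^{-j}\rho(t_j)\to\infty.$$
Let $\chi$ be smooth, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Set
$$g=\sum_j\gamma_j\chi(t/t_j)e^{ix_1/t_j},\qquad v=t(\rho Z+g),\qquad\Theta=\rho\,(Ze_t-t\sigma)+ge_t+h.$$
Here $h$ is the horizontal field with $\operatorname{div}_xh=-\rho'(Z-t\partial_tZ)-\partial_tg$, obtained by integrating each exponential in its own direction. Then $\operatorname{div}\Theta=0$, and by (7.2),
$$\Theta-A^*\nabla v=h-t\rho'Ze_t-tA^*\nabla g.$$

Each exponential in $\operatorname{div}_xh$ has frequency comparable to $1/t$ on its support. Also $\gamma_j\le\delta2^{-j}\rho(t)$ for $t\le t_j$. Therefore $|h|+t|\rho'|+t|\nabla g|\lesssim\delta\rho\,\omega$, where
$$\omega(t)=\frac1{(1+t)(1+\log(1+1/t))}+\sum_j2^{-j}\frac t{t_j}1_{\{t\le t_j\}}.$$
The function $\omega$ is bounded, and $\sup_{t/2<s<3t/2}\omega(s)$ belongs to $L^2(dt/t)$, uniformly in the choice of the $t_j$. For small $\delta$ it follows that $|\nabla v|\approx\rho$, $|\Theta|\lesssim\rho$ and $|v|\lesssim t\rho$.

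Define
$$B\xi=\frac{\langle\xi,\nabla v\rangle}{|\nabla v|^2}(\Theta-A^*\nabla v),\qquad A'=A+B^*,\qquad A_1=(1-i\theta)A'.$$
Then $|B|\lesssim\delta\omega$, so $\|A_1-A_0\|_{\mathcal C}\lesssim\delta$ and $A_1$ is elliptic. Differentiating the formulas gives $|\nabla A_1|\lesssim1/t$. By construction, $(A')^*\nabla v=\Theta$.

Fix $\varphi\in C_0^\infty(\mathbb R^n)$ with $\int\varphi=1$. Let $f_j=\varphi e^{ix_1/t_j}$ and $u_j=P_1f_j$. The vertical component of $\Theta$ is $\rho(Z-t\partial_tZ)+g$. Since $\hat\varphi$ decays rapidly and $\sum_l\gamma_lt_l<\infty$,
$$\lim_{t\to0}\int f_j\,\overline{\Theta_t(x,t)}\,dx=\gamma_j+O(1).$$

Let $\eta\in C_0^\infty(\mathbb R^{n+1})$ be real and equal to $1$ near $\operatorname{supp}\varphi\times\{0\}$. The limit above equals $-\iint\langle\nabla(\eta u_j),\Theta\rangle$. Since $v$ has zero trace, we may test the equation for $u_j$ against $\eta v$, which gives
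$$\iint\langle\nabla(\eta u_j),\Theta\rangle=\iint u_j\langle\nabla\eta,\Theta\rangle-\bar v\,\langle A'\nabla u_j,\nabla\eta\rangle.$$
By Caccioppoli's inequality and the integrability of $\rho$ near $0$,
$$\gamma_j\lesssim1+\iint_{\operatorname{supp}\eta}\rho(t)\big(|u_j|+t|\nabla u_j|\big)\lesssim1+\|\widetilde Nu_j\|_{L^1(\Delta_C)},$$
with constants independent of $j$. Thus $\|\widetilde Nu_j\|_p\to\infty$ for every $1\le p\le\infty$, while $\|f_j\|_p=\|\varphi\|_p$. This proves Theorem 1.8. ∎
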